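\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathfrak M}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Dimension-free estimates for polynomial and prime averages]
{Dimension-free estimates for polynomial and prime averages over cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal functions which average along polynomial orbits, or along the primes, in each of $d$ variables are bounded on $\ell^p$ for all $p\in(1,\infty]$, with constants independent of $d$. The averages are assumed to be symmetric, and this assumption cannot be removed. In the polynomial case $d$ may even grow with the dyadic scale, at an arbitrary rate. This gives a polynomial pointwise ergodic theorem for infinitely many commuting transformations. The main point is that the circle method can be run in one variable at a time, the contributions of the variables being added up by means of a Dirichlet form.
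\end{abstract}

\maketitle

\section{Introduction}

For $b,N\in\N$ let $B_N:=[-N,N]^b\cap\Z^b$, and let $\mathbb P_N$ consist of the first $N$ odd primes and their negatives. Given polynomial maps $P_1,\dots,P_d:\Z^b\to\Z^{d'}$ with integer coefficients, consider the averages
\begin{align*}
\mathcal R_Nf(x)&:=\E_{n_1,\dots,n_d\in B_N}f\bigl(x-P_1(n_1)-\dots-P_d(n_d)\bigr),&&x\in\Z^{d'},\\
\mathcal P_Nf(x)&:=\E_{y\in\mathbb P_N^d}f(x-y),&&x\in\Z^d.
\end{align*}

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty]$. If $P_1,\dots,P_d$ are odd and have degree at most $D$, then
\begin{equation}\label{eq:main}
\big\|\sup_{N\in\N}|\mathcal R_Nf|\big\|_{\ell^p(\Z^{d'})}\le C_{p,b,D}\|f\|_{\ell^p(\Z^{d'})},
\end{equation}
with a constant independent of $d$, $d'$ and the coefficients. The same holds for arbitrary maps of degree at most $D$ vanishing at the origin, if the terms $P_i(n_i)$ are also averaged over independent signs. Moreover, with $C_p$ independent of $d$,
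\[
\big\|\sup_{N\in\N}|\mathcal P_Nf|\big\|_{\ell^p(\Z^d)}\le C_p\|f\|_{\ell^p(\Z^d)}.
\]
\end{theorem}

Typical orbits are $(n_1^3,\dots,n_d^3)$, $n_1^3+\dots+n_d^3$ and $(\pm n_1^2,\dots,\pm n_d^2)$. The symmetry is needed: if $P\in\Z[x]$ and $P(0)=0$, then the averages along $(P(n_1),\dots,P(n_d))$ obey dimension-free bounds for $p\in(1,\infty)$ if and only if $P$ is odd; see Proposition~\ref{prop:odd}. There is no dimension-free weak type $(1,1)$ bound even for $P(n)=n$, by \cite{Ald} and \cite{KMPW}.

For fixed $d$, inequality \eqref{eq:main} is known. It is due to Bourgain \cite{B1,B2} in one variable, and the corresponding result for the primes is due to Bourgain and Wierdl \cite{W}. Mirek, Stein and Trojan \cite{MST} treat general polynomial maps, with constants that are independent of the coefficients but depend on the number of variables. Iterating the case $d=1$ gives the bound $C^d$.

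The linear case $P_i(n)=ne_i$ is the Hardy--Littlewood maximal function over discrete cubes. Its dimension-free boundedness was proved by Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} for $p>3/2$, and recently by Mirek, Szarek and Wr\'obel \cite{MSW} for all $p>1$. The continuous analogue is Bourgain's theorem \cite{B3}, and discrete Euclidean balls and spheres are the subject of \cite{JS,HNW}. We know of no earlier dimension-free estimate for nonlinear $P_i$ or for the primes, even when $p=2$.

Our proof allows the number of variables to increase with the scale, and so it yields a convergence theorem in infinite dimensions.

\begin{theorem}\label{thm:ergodic}
Let $\tau_1,\tau_2,\dots$ be commuting invertible measure-preserving transformations of a probability space $X$. Let $P_1,P_2,\dots\in\Z[x]$ be odd and of degree at most $D$, and let $1\le d_0\le d_1\le\cdots$ be arbitrary integers. For $2^k\le N<2^{k+1}$ set
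\[
A_Nf(x):=\E_{n\in([-N,N]\cap\Z)^{d_k}}f\bigl(\tau_1^{P_1(n_1)}\cdots\tau_{d_k}^{P_{d_k}(n_{d_k})}x\bigr).
\]
If $p\in(1,\infty]$ and $f\in L^p(X)$, then $\|\sup_N|A_Nf|\|_{L^p(X)}\le C_{p,D}\|f\|_{L^p(X)}$, and $A_Nf$ converges almost everywhere.
\end{theorem}

When $d_k\to\infty$, the underlying cubes form a F\o lner sequence in $\bigoplus_{\N}\Z$ which is not tempered. So Lindenstrauss's theorem \cite{Lin} does not apply even for linear $P_i$.

Both theorems will be transferred from one inequality, which we treat in two cases at once.
\begin{itemize}
\item In the \emph{polynomial case}, $\gamma(u):=(u^\alpha)_{1\le|\alpha|\le D}\in\R^m$ for $u\in\R^b$, and $Y_N:=\gamma(n)$ with $n$ uniformly distributed in $B_N$.
\item In the \emph{prime case}, $b=D=m=1$, $\gamma(u):=u$, and $Y_N$ is uniformly distributed in $\mathbb P_N$.
\end{itemize}
Let $\nu_N$ be the law of $\pm Y_N$, with an independent random sign. Fix integers $1\le d_0\le d_1\le\dots\le d$, and put $I_k:=[2^k,2^{k+1})\cap\Z$. For $N\in I_k$ let $T_N$ act on functions on $(\Z^m)^d$ by convolution with $\nu_N$ in each of the first $d_k$ variables.

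\begin{theorem}\label{thm:universal}
In the prime case assume that $(d_k)$ is constant. Then for every $p\in(1,\infty]$,
\[
\big\|\sup_{N\in\N}|T_Nf|\big\|_{\ell^p(\Z^{md})}\le C_{p,b,D}\|f\|_{\ell^p(\Z^{md})}.
\]
\end{theorem}

The multiplier of $T_N$ is large near many rational points, and the usual tools for such multipliers lose a constant factor for each dimension. We therefore rely on positivity outside $\ell^2$, and follow the architecture of Bourgain's original argument \cite{B1,B2}. The operators $T_N$ are compared with positive models $T_N^s$, which retain the arithmetic only modulo a number $Q_s$. The models converge geometrically in $\ell^2$ and have uniformly bounded maximal functions on $\ell^p$, but $T^s_N$ is available only for $N\ge2^{2^s}$.

The smaller scales require a bound $O(J^\eps)$ for the first $J$ dyadic blocks. For $d=1$, Bourgain \cite{B2} obtained it by expanding a high power of the dual operator: a product of averages at large scales has its spectrum near rationals, where all smaller averages look alike. The central new step, Proposition~\ref{prop:multi}, is a dimension-free form of this fact. We cut to major arcs in a single variable at a time, and sum over the variables using the Leibniz rule for a Dirichlet form.

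Within a dyadic block we use the difference estimate of \cite{MSW}, whose proof we adapt. The growth of $d_k$ is handled by combining Rota's dilation \cite{Rota} with the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\subsection{Notation}
We write $e(t):=e^{2\pi it}$ and $\widehat f(\xi):=\sum_xe(x\cdot\xi)f(x)$. Points of $\T^{md}$ are written $\xi=(\xi_1,\dots,\xi_d)$ with $\xi_i\in\T^m$. A translation-invariant operator is identified with its multiplier. Thus $|T|$ is the modulus of the multiplier, while $\|T\|_p$ is the norm on $\ell^p$. For a function $\lambda$ on $\T^m$ we put $\lambda^{[j]}(\xi):=\prod_{i\le j}\lambda(\xi_i)$. With
\[
S_N(\xi):=\E\,e(\xi\cdot Y_N),\qquad a_N:=\widehat{\nu_N}=\operatorname{Re}S_N,
\]
we have $T_N=a_N^{[d_k]}$ for $N\in I_k$. Constants $C,c>0$ may depend on $b$, $D$ and the exponents involved, but never on $d$, $(d_k)$, $N$ or $s$. Maximal operators are interpolated after linearization. The hypothesis of Theorem~\ref{thm:universal} is in force throughout.

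\section{Estimates in one variable}

In the polynomial case let $L_t:=t$, let $\Gamma$ be the group generated by $\gamma(\Z^b)$, and let $H\subset\T^m$ be its annihilator, which is finite. In the prime case let $L_t:=t\log(e+t)$, let $\Gamma$ be the set of odd integers, and let $H:=\{0,\frac12\}$. In both cases, for each $h\in H$ the function $y\mapsto e(h\cdot y)$ is constant on $\Gamma$ and equal to $\pm1$. Moreover $\Gamma+|H|\Z^m=\Gamma$. Put
\[
|\theta|_t:=\max_\alpha L_t^{|\alpha|}|\theta_\alpha|,\qquad
\omega_N(\xi):=\min\bigl\{1,\min_{h\in H}|\xi-h|_N^2\bigr\},
\]
using smallest representatives on $\T^m$. Then $|\theta|_{t'}\ge(t'/t)|\theta|_t$ for $t'\ge t$, and $|\theta|_{2t}\le4^D|\theta|_t$. Let $\ord r$ be the order of a rational point $r\in\T^m$, and define
\[
\MM_N(R):=\{r+\theta:\ \ord r\le R,\ |\theta|_N\le R\},\qquad
\Phi_N(\theta):=\E\,e(\theta\cdot\gamma(L_Nu)),
\]
where $u$ is uniformly distributed in $[-1,1]^b$. We have
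\begin{equation}\label{eq:vdc}
|\Phi_N(\theta)|\le(1+|\theta|_N^2)^{-c},\qquad\theta\in\R^m.
\end{equation}
For large $|\theta|_N$ this follows from van der Corput's bound $|\Phi_N(\theta)|\le C|\theta|_N^{-1/D}$; see \cite[Proposition~2.1]{SW}. For the remaining $\theta$ it follows from Taylor's formula and compactness, because $\gamma(u)$ has a nondegenerate covariance.

The next lemma collects the classical estimates that we use.

\begin{lemma}\label{lem:circle}
There are $\kappa>0$ and numbers $G(r)$, with $|G(r)|\le1$ and $|G(r)|<1$ for $r\notin H$, such that for all $A\ge1$ and $N\ge3$:
\begin{enumerate}
\item[(i)] $|S_N(\xi)|\le C_AR^{-\kappa}$ if $1\le R\le(\log N)^A$ and $\xi\notin\MM_N(R)$;
\item[(ii)] $|S_N(r)-G(r)|\le C_A(\log N)^{-A}$ if $\ord r\le(\log N)^A$;
\item[(iii)] $|S_N(r+\theta)-G(r)\Phi_N(\theta)|\le C(\log N)^{-1/2}$ if $\ord r\le\log N$ and $|\theta|_N\le\log N$.
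\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=\ord r$. In the polynomial case let $G(r)$ be the mean of $e(r\cdot\gamma(n))$ over $n\in(\Z/q\Z)^b$. The term $n=0$ equals $1$, so $|G(r)|=1$ only for $r\in H$. Splitting $B_N$ into residue classes gives $S_N(r+\theta)=G(r)\Phi_N(\theta)+O(q(1+|\theta|_N)/N)$, and hence (ii) and (iii). Part (i) is Weyl's inequality in its inverse form: if $|S_N(\xi)|\ge\delta$, then $\xi\in\MM_N(C\delta^{-C})$. See \cite[Theorem~8.6]{GT}, applied to the circle with equal side lengths.

In the prime case let $G(r)=\mu(q)/\varphi(q)$ and $x_N=\max\mathbb P_N$. The theorems of Vinogradov and Siegel--Walfisz \cite[Theorem~13.6 and Corollary~5.29]{IK}, with partial summation, give for every $A$ some $A'\ge A$ with the following property. Outside $\MM_N((\log N)^{A'})$ we have $S_N=O((\log N)^{-A})$, and on this set
\[
S_N(r+\theta)=G(r)\cdot\frac1N\int_2^{x_N}\frac{\cos(2\pi\theta x)}{\log x}\,dx+O((\log N)^{-A}).
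\]
By the prime number theorem, the factor multiplying $G(r)$ is $1+O((\log N)^{-A})$ at $\theta=0$, and it always differs from $\Phi_N(\theta)$ by $O(\log\log N/\log N)$. It is also $O(|\theta|_N^{-1}+N^{-1/3})$, by the second mean value theorem on $[\sqrt{x_N},x_N]$. As $|G(r)|\le Cq^{-1/2}$, all three parts follow.
\end{proof}

Fix a large constant $C_0$ and a small constant $c_0$. A symmetric probability measure $\nu$ will be called \emph{$N$-adapted} if it is supported in $\{y\in\Gamma:|y_\alpha|\le C_0L_N^{|\alpha|}\}$. It is \emph{$N$-regular} if in addition $1-|\widehat\nu|\ge c_0\omega_N$. For an $N$-adapted measure and $h\in H$,
\begin{equation}\label{eq:taylor}
\widehat\nu(h+\theta)=\pm\widehat\nu(\theta),\qquad 1-\widehat\nu(\theta)\le C|\theta|_N^2,
\end{equation}
where the sign depends only on $h$, and is $+$ in the polynomial case.

\begin{lemma}\label{lem:regular}
There is $N_*$ such that $\nu_N$ is $N$-regular for $N\ge N_*$. If $\nu$ is $N$-regular and $\sigma$ is $N$-adapted, then
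\begin{equation}\label{eq:relative}
|\widehat\sigma-\widehat\nu|\le C\|\widehat\sigma-\widehat\nu\|_\infty\,(1-|\widehat\nu|).
\end{equation}
\end{lemma}

\begin{proof}
The vectors $(L_N^{-|\alpha|}Y_{N,\alpha})_\alpha$ are bounded and converge in law to $\gamma(u)$. Hence, if $c_1$ is small and $|\theta|_N\le c_1$, then $1-|a_N(\theta)|\ge c\,\E(\theta\cdot Y_N)^2\ge c|\theta|_N^2$. By Lemma~\ref{lem:circle}(i) there is $R_0$ with $|a_N|\le1/2$ outside $\MM_N(R_0)$. Inside this set, Lemma~\ref{lem:circle}(iii) and \eqref{eq:vdc} give $|a_N(r+\theta)|\le1-c$ for large $N$, unless $r\in H$ and $|\theta|_N\le c_1$. This proves the first claim.

The trigonometric polynomial $\lambda=\widehat\sigma-\widehat\nu$ is even and vanishes at $0$. Bernstein's inequality for its second derivatives gives $|\lambda(h+\theta)|=|\lambda(\theta)|\le C\|\lambda\|_\infty|\theta|_N^2$. Thus $|\lambda|\le C\|\lambda\|_\infty\omega_N$, which gives \eqref{eq:relative}.
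\end{proof}

We now define the models. Put
\[
M_s:=2^{2^s},\qquad R_s:=2^{s/4},\qquad Q_s:=\lfloor R_s\rfloor!.
\]
We always assume $s\ge s_0$, with $s_0$ large. In particular $M_{s-1}\ge N_*$, $R_s\le\log M_{s-1}$, $2R_sQ_{s+1}\le M_{s-1}^{1/2}$, and $|H|$ divides $Q_s$. For $x\in\R^m$ let $[x]_Q$ be the random point of $Q\Z^m$ which equals $y$ with probability $\prod_\alpha(1-|x_\alpha-y_\alpha|/Q)_+$. For $N\ge M_s$ let $\nu_N^s$ be the law of
\[
\pm\bigl(Y_{M_{s-1}}+[\gamma(L_Nu)]_{Q_s}\bigr),
\]
all random choices being independent. Then
\[
a_N^s:=\widehat{\nu_N^s}=\operatorname{Re}\bigl(S_{M_{s-1}}\Psi_N\bigr),\qquad\Psi_N(\xi):=\E\,e\bigl(\xi\cdot[\gamma(L_Nu)]_{Q_s}\bigr).
\]
Write $\xi=r+\theta$, where $r$ is a nearest point of $Q_s^{-1}\Z^m$. Then $\Psi_N(\xi)=\Psi_N(\theta)$. By Poisson summation, $\Psi_N(\theta)$ is the average of the numbers $\Phi_N(\theta+v/Q_s)$, $v\in\Z^m$, with the weights $\prod_\alpha\operatorname{sinc}^2(Q_s\theta_\alpha+v_\alpha)$, where $\operatorname{sinc}t=\sin(\pi t)/(\pi t)$. These weights sum to $1$. Together with Taylor's formula this gives
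\begin{equation}\label{eq:Psi}
|\Psi_N(\xi)|\le(1+|\theta|_N^2)^{-c},\qquad|\operatorname{Im}\Psi_N(\xi)|\le C|\theta|_N,\qquad1-\operatorname{Re}\Psi_N(\xi)\le C|\theta|_N^2.
\end{equation}

\begin{lemma}\label{lem:model}
For $N\ge M_s$ the measure $\nu_N^s$ is $N$-regular, and $\|a_N-a_N^s\|_\infty\le C2^{-cs}$.
\end{lemma}

\begin{proof}
Write $M=M_{s-1}$, $Q=Q_s$, $R=R_s$, and $\xi=r+\theta$ as above. The measure is clearly $N$-adapted. If $r\in H$, or if $|\theta|_N\ge c_1$, then regularity at $\xi$ follows from the first bound in \eqref{eq:Psi}. Otherwise some coordinate of $\xi-h$ has modulus at least $1/(2Q)$, for each $h\in H$. Then $\omega_M(\xi)=1$ and $|a_N^s(\xi)|\le|a_M(\xi)|+Cc_1\le1-c$, provided that $c_1$ is small.

All points of order at most $R$ belong to $Q^{-1}\Z^m$. If $\xi\in\MM_N(R)$, then $\ord r\le R$ and $|\theta|_N\le R$. In this case $\Psi_N(\xi)=\Phi_N(\theta)+O(QR/N)$. Since $N\ge M^2$, we also have $S_M(\xi)=S_M(r)+O(R/M)$. By Lemma~\ref{lem:circle}(ii) and (iii), both $a_N^s(\xi)$ and $a_N(\xi)$ equal $\operatorname{Re}(G(r)\Phi_N(\theta))+O(2^{-cs})$.

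If $\xi\notin\MM_N(R)$, then $|a_N(\xi)|\le CR^{-\kappa}$. Either $|\theta|_N>R$, and then $|\Psi_N(\xi)|\le R^{-c}$. Or $\ord r>R$, and then $\xi\notin\MM_M(R)$ because $M/(2Q)>R$, so that $|S_M(\xi)|\le CR^{-\kappa}$.
\end{proof}

For $N\in I_k$ with $N\ge M_s$ we put $T_N^s:=(a_N^s)^{[d_k]}$.

\section{Dimension-free estimates for differences}

The following lemma plays the role of the fractional integration argument in \cite{MSW}.

\begin{lemma}\label{lem:extra}
Let $1\le p_0<p\le2$. Let $F(w)=(F_j(w))_j$ be a finite family of operators, holomorphic for $|w|\le c_1$, and let $\|F\|_p$ denote the norm of $f\mapsto\max_j|F_jf|$. Suppose that $\|F(w)\|_2\le C_1$ on this disc, and that $\|F(w)\|_{p_0}\le C_1w^{-A}$ for $0<w\le c_1$. Then $\|F(0)\|_p$ is bounded in terms of $p,p_0,A,c_1,C_1$ only.
\end{lemma}

\begin{proof}
For $l\in\N$ and $0<h\le c_1/(2l)$ let $F^h:=\sum_{n=1}^l(-1)^{n-1}\binom lnF(nh)$. Cauchy's estimates give $\|F^h-F(0)\|_2\le C_lh^l$, while $\|F^h\|_{p_0}\le C_lh^{-A}$. Hence $\|F^h-F^{h/2}\|_p\le C_lh^{l\vartheta-A(1-\vartheta)}$, where $1/p=(1-\vartheta)/p_0+\vartheta/2$. Choose $l$ so that the exponent is positive, and sum over $h=2^{-n}c_1/(2l)$, $n\ge0$.
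\end{proof}

\begin{proposition}\label{prop:diff}
Let $\nu$ be $N$-regular, $a=\widehat\nu$, and $j\le d$.
\begin{enumerate}
\item[(i)] If $|\lambda|\le1$ and $|\lambda-a|\le\delta(1-|a|)$, then $|\lambda^{[j]}-a^{[j]}|\le4\delta$.
\item[(ii)] If $\sigma$ is $N$-adapted, $\beta\in[0,1]$ and $p\in(1,2]$, then
\[
\big\|((1-\beta)a+\beta\widehat\sigma)^{[j]}-a^{[j]}\big\|_p\le C_p\beta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We shall use repeatedly that
\begin{equation}\label{eq:one}
\sum_ix_i\prod_{i'\ne i}(1-x_{i'})\le1\qquad\text{for }x_i\in[0,1].
\end{equation}
In (i) we may assume $\delta\le1/2$. Then $\max(|a|,|\lambda|)\le1-(1-|a|)/2$. Telescoping and \eqref{eq:one} give the bound $2\delta$.

In (ii) we may assume $\beta\le1/2$. Put $F(z):=((1-z)a+z\widehat\sigma)^{[j]}$. For $z\in[0,1]$ this is convolution with a probability measure. If $x\in[0,1/2]$, $|w|\le c_1$ and $z=x+w$, then by \eqref{eq:relative},
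\[
|(1-z)a+z\widehat\sigma|\le1-\tfrac12(1-|a|)+Cc_1(1-|a|)\le1
\]
for small $c_1$. So Lemma~\ref{lem:extra} applies to $w\mapsto(F(x+w)-F(x))/w$, with $p_0=A=1$. It gives $\|F'(x)\|_p\le C_p$, and we integrate over $x\in[0,\beta]$.
\end{proof}

Both $\nu_{N+1}$ and $\nu_{N+1}^s$ are obtained from their predecessors by mixing in an $N$-adapted measure with weight $O(1/N)$. Therefore, for $p\in(1,2]$,
\begin{equation}\label{eq:diff}
\|T_{N+1}-T_N\|_p\le\frac{C_p}N,\qquad\|T^s_{N+1}-T^s_N\|_p\le\frac{C_p}N,\qquad N,N+1\in I_k.
\end{equation}
In particular, the maximal functions over a single block $I_k$ are bounded on $\ell^p$, uniformly in $k$. Lemmas~\ref{lem:regular} and \ref{lem:model} and Proposition~\ref{prop:diff}(i) also give
\begin{equation}\label{eq:delta}
|T_N-T_N^s|\le\delta_s:=C2^{-cs},\qquad N\ge M_s.
\end{equation}

We shall need two standard consequences of the Rademacher--Menshov argument.

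\begin{lemma}\label{lem:RM}
\begin{enumerate}
\item[(i)] Let $\lambda_N$ be multipliers with $|\lambda_{N+1}-\lambda_N|\le C2^{-k}$ for $N,N+1\in I_k$, and let $\eta_k:=\max_{N\in I_k}|\lambda_N|\le C$. Then
\[
\Big\|\Big(\sum_k\max_{N\in I_k}|\lambda_Nf|^2\Big)^{1/2}\Big\|_2\le C\Big\|\sum_k\eta_k^{1/2}\Big\|_\infty^{1/2}\|f\|_2.
\]
\item[(ii)] If $|\lambda_1|,\dots,|\lambda_J|\le\delta\le V$ and $\sum_k|\lambda_{k+1}-\lambda_k|\le V$, then
\[
\big\|\max_k|\lambda_kf|\big\|_2\le C\log(2J)\sqrt{\delta V}\,\|f\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Binary expansion gives
\[
\max_{0\le n<2^k}|v_n|\le|v_0|+\sum_{l=1}^k\Big(\sum_{0\le j<2^l-1}|v_{(j+1)2^{k-l}}-v_{j2^{k-l}}|^2\Big)^{1/2}.
\]
Apply this and Plancherel's theorem. In (i), the squares of the multipliers at level $l$ in the block $I_k$ add up to at most $C2^l\min(\eta_k,2^{-l})^2\le C2^{-l/2}\eta_k^{1/2}$. In (ii), they add up to at most $2\delta V$ at each level.
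\end{proof}

\section{Increasing the dimension at a fixed scale}

\begin{proposition}\label{prop:partial}
Let $M\ge N_*$, $a=a_M$ and $p\in(1,2]$. The following hold uniformly in $M$.
\begin{enumerate}
\item[(i)] $\|\sup_k|a^{[d_k]}f|\|_p\le C_p\|f\|_p$.
\item[(ii)] If $|\lambda-a|\le\delta(1-|a|)$ and $\delta\le c$, then $\|\sup_k|(\lambda^{[d_k]}-a^{[d_k]})f|\|_2\le C\delta\|f\|_2$.
\item[(iii)] $\sum_k|a^{[d_{k+1}]}-a^{[d_k]}|\le C$.
\end{enumerate}
\end{proposition}

If $(d_k)$ is constant, this is trivial or contained in Proposition~\ref{prop:diff}(i). So we consider the polynomial case, where \eqref{eq:taylor} and regularity give
\begin{equation}\label{eq:gap}
|a|\le1-c\psi,\qquad\psi:=1-a.
\end{equation}
For $t\in(j-1,j]$, $j\le d$, let $\LL_t$ be the multiplier $-\psi(\xi_j)$. Let $\Omega_t^w:=\exp(w\int_0^t\LL_s\,ds)$.

\begin{lemma}\label{lem:mart}
Let $w\in(0,1]$ and $p\in(1,2]$. Let $U_t$, $t\in[0,d]$, be a continuous and piecewise $C^1$ family of translation-invariant operators with $\dot U_t=w\LL_tW_t$. Suppose that
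\[
\Big\|\Big(\sum_n|V_nf_n|^2\Big)^{1/2}\Big\|_p\le\Lambda\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\|_p
\]
for every choice of the $V_n$ among the translation-invariant operators $U_t,W_t$. Then
\[
\big\|\sup_t|\Omega_t^wU_t\Omega_t^wf|\big\|_p\le C_p\Lambda\|f\|_p.
\]
\end{lemma}

\begin{proof}
Let $Z_t$ be the random walk from $0$ which, during $(j-1,j]$, jumps at rate $w$ in the $j$-th variable according to $\nu_M$. Put $X_t=x+Z_t$. Norms refer to the product of counting measure in $x$ and probability. For a function $\varphi_t(x)$ let $\partial_s\varphi:=\varphi_s(X_s)-\varphi_s(X_{s-})$ and
\[
I_t^\varphi:=\int_0^tw\LL_s\varphi_s(X_s)\,ds,\qquad J_t^\varphi:=\sum_{s\le t}\partial_s\varphi,\qquad[\varphi]:=\Big(\sum_s|\partial_s\varphi|^2\Big)^{1/2}.
\]
The process $J^\varphi-I^\varphi$ is a martingale. Since $\nu_M$ is symmetric and counting measure is invariant, the reversed path is a walk of the same kind. Reversal changes the sign of the jumps $\partial_s\varphi$. Thus $(J^\varphi+I^\varphi)_d-(J^\varphi+I^\varphi)_t$ is a martingale in reversed time. Both martingales have square function $[\varphi]$, so the Burkholder--Davis--Gundy and Doob inequalities give
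\[
\big\|\sup_t|I^\varphi_t|\big\|_p+\big\|\sup_t|J^\varphi_t|\big\|_p\le C_p\|[\varphi]\|_p,\qquad\|[\varphi]\|_p\le C_p\|J_d^\varphi+I_d^\varphi\|_p.
\]
For $g_t:=\Omega^w_tf$ we have $J_d^g+I_d^g=g_d(X_d)-f(X_0)$, whence $\|[g]\|_p\le C_p\|f\|_p$. For a fixed path, $\partial_s(Ug)$ is $U_s$ applied to $\partial_sg$ as a function of $x$, and likewise for $W$. Hence $\|[Ug]\|_p+\|[Wg]\|_p\le C_p\Lambda\|f\|_p$. Finally,
\[
(U_tg_t)(X_t)=U_0f(X_0)+J_t^{Ug}+I_t^{Ug}+I_t^{Wg},
\]
and for fixed $x$ the expectation of the left-hand side is $\Omega_t^wU_tg_t(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partial}]
Part (iii) follows from \eqref{eq:gap}, since $\sum_j(1-x_j)\prod_{i<j}x_i\le1$ for $x_i\in[0,1]$. For a function $\lambda$ on $\T^m$ let $\lambda^{[t]}$ interpolate linearly between consecutive products $\lambda^{[j]}$. We claim that
\begin{equation}\label{eq:L2partial}
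|\lambda|\le1-c\psi,\quad|1-\lambda|\le C\psi\qquad\Longrightarrow\qquad\big\|\max_{j\le d}|\lambda^{[j]}f|\big\|_2\le C'\|f\|_2.
\end{equation}
Indeed, take $w=c/2$ and $U_t=\lambda^{[t]}\Omega_t^{-2w}$. Then $|U_t|\le C$ and $|\dot U_t|\le C|\LL_t|$, so Lemma~\ref{lem:mart} applies with $p=2$.

For (ii), apply \eqref{eq:L2partial} to $a+z(\lambda-a)/\delta$, with $z$ in a small fixed disc. Schwarz's lemma in $\ell^2(\ell^\infty)$, evaluated at $z=\delta$, gives the claim.

For (i) we make the walk lazy, in the spirit of \cite{Pis,B3}. Let $w\in(0,1]$, $A_t:=(w+(1-w)a)^{[t]}$, and $U_t^n:=A_t\Omega_t^{2nw}$ for $n\ge0$. These are convolutions with probability measures. For $t\in(j-1,j)$ we have $\dot U^n_t=w\LL_tW^n_t$, where
\[
W_t^n=w^{-1}(1-w)A_{j-1}\Omega_t^{2nw}+2nU_t^n.
\]
The kernels satisfy $A_{j-1}\le w^{-1}A_t$, and so $0\le W_t^n\le(w^{-2}+2n)U_t^n$.

Let $1/q_n=1-2^{-n}$, and let $\Lambda_n$ be the norm of $f\mapsto\sup_t|U_t^nf|$ on $\ell^{q_n}$. Then $\Lambda_0\le1$. Interpolation between $\ell^1(\ell^1)$ and $\ell^{q_n}(\ell^\infty)$ verifies the hypothesis of Lemma~\ref{lem:mart} for the exponent $q_{n+1}$, with $\Lambda=(w^{-2}+2n)\Lambda_n^{1/2}$. Since $U^{n+1}_t=\Omega^w_tU^n_t\Omega^w_t$, induction gives $\Lambda_n\le C_nw^{-4}$.

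Choose $n$ with $q_n<p$. We have $U^n_j=\lambda_w^{[j]}$, where $\lambda_w=(w+(1-w)a)e^{-2nw\psi}$. By \eqref{eq:gap}, $\lambda_w$ satisfies the hypothesis of \eqref{eq:L2partial} for all complex $w$ in a small disc. As $\lambda_0=a$, Lemma~\ref{lem:extra} gives (i).
\end{proof}

\section{The maximal function of a model}\label{sec:model}

Fix $s$, and write $Q=Q_s$ and $M=M_{s-1}$. Decompose $\xi_i=r_i+\theta_i$, where $r_i$ is a nearest point of $Q^{-1}\Z^m$. Put $d_k:=d_0$ for $k<0$, and for $k\in\Z$ let
\[
\rho_k^2:=\sum_{i\le d_k}|\theta_i|_{2^k}^2,\qquad
\HH_k:=\exp\Big(-\sum_{i\le d_k}\sum_\alpha L_{2^k}^{2|\alpha|}Q^{-2}\sin^2(\pi Q\xi_{i,\alpha})\Big).
\]
Then $\rho_{k+1}\ge2\rho_k$, and $-\log\HH_k$ is comparable with $\rho_k^2$. Each of $\HH_k$ and $\HH_{k+1}/\HH_k$ is the square of a convolution with a symmetric probability measure. By Rota's theorem \cite{Rota}, $(\HH_kf)_k$ is therefore the image of a reverse martingale under a fixed conditional expectation; see also \cite[Chapter~IV]{St}. With $\mathcal D_k:=\HH_k-\HH_{k+1}$, the inequalities of Doob and Burkholder give
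\begin{equation}\label{eq:rota}
\big\|\sup_k|\HH_kf|\big\|_p+\Big\|\Big(\sum_k|\mathcal D_kf|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p,\qquad1<p<\infty.
\end{equation}

\begin{lemma}\label{lem:modelmult}
If $N\in I_k$ and $N\ge M_s$, then $|T_N^s|\le C\rho_k^{-c}$ and $|T_N^s-a_M^{[d_k]}|\le C\rho_k$. Consequently,
\begin{equation}\label{eq:zeta}
\big|T_N^s-a_M^{[d_k]}\HH_k\big|\le C\zeta_k,\qquad\zeta_k:=\min(\rho_k,\rho_k^{-1})^c.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Psi}, $|T_N^s|\le\prod_{i\le d_k}(1+|\theta_i|_N^2)^{-c}\le(1+\rho_k^2)^{-c}$. For the second bound we may assume $\rho_k\le1$. Let $x_i=1-|a_M(\xi_i)|$, $y_i=|\theta_i|_{2^k}$ and $x=\sum_{i\le d_k}x_i$. Since $|\operatorname{Im}S_M(\xi_i)|^2\le2x_i$, we get from \eqref{eq:Psi}
\[
|a_N^s(\xi_i)-a_M(\xi_i)|\le C\sqrt{x_i}\,y_i+Cy_i^2\le x_i/2+Cy_i^2.
\]
So both $|a^s_N(\xi_i)|$ and $|a_M(\xi_i)|$ are at most $\exp(-x_i/2+Cy_i^2)$. Telescoping and the Cauchy--Schwarz inequality bound the difference of the products by $C(\sqrt x\rho_k+\rho_k^2)e^{-x/2}\le C\rho_k$.
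\end{proof}

Note that $\sum_k\zeta_k^\vartheta\le C_\vartheta$ for every $\vartheta>0$, because $\rho_k$ grows geometrically.

\begin{proposition}\label{prop:model}
For $p\in(1,2]$ we have $\|\sup_{N\ge M_s}|T_N^sf|\|_p\le C_p\|f\|_p$.
\end{proposition}

\begin{proof}
This is the bootstrap of Nagel, Stein and Wainger \cite{NSW}, in the form given by Carbery \cite{Car}; see also \cite{BMSW,MSZ}. The maximal function of the positive operators $a_M^{[d_k]}\HH_k$ is bounded, by \eqref{eq:rota} and Proposition~\ref{prop:partial}(i). For $k\ge2^s$ let $\mathcal M_kf:=\max_{N\in I_k}|(T_N^s-a_M^{[d_k]}\HH_k)f|$. Since $f=\sum_{j\in\Z}\mathcal D_{k+j}f$ in $\ell^2$,
\[
\sup_k\mathcal M_kf\le\sum_{j\in\Z}\mathcal S_jf,\qquad\mathcal S_jf:=\Big(\sum_k(\mathcal M_k\mathcal D_{k+j}f)^2\Big)^{1/2}.
\]
We have $|\mathcal D_k|\le C\min(\rho_{k+1},\rho_k^{-1})^c$, and hence $\zeta_k|\mathcal D_{k+j}|\le C2^{-c|j|}$. It follows that $\sum_k(\zeta_k|\mathcal D_{k+j}|)^{1/2}\le C2^{-c|j|/4}$. By \eqref{eq:diff}, \eqref{eq:zeta} and Lemma~\ref{lem:RM}(i),
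\begin{equation}\label{eq:Sj}
\|\mathcal S_jf\|_2\le C2^{-c|j|/8}\|f\|_2.
\end{equation}
This proves the proposition for $p=2$.

Suppose that it holds for some $p_0\in(1,2]$. By positivity, the map $(f_k)\mapsto(\mathcal M_kf_k)$ is then bounded on $\ell^{p_0}(\ell^\infty)$. By \eqref{eq:diff} it is bounded on $\ell^r(\ell^r)$ for every $r\in(1,2)$. Interpolation shows that it is bounded on $\ell^p(\ell^2)$ whenever $\frac12<\frac1p<\frac12+\frac1{2p_0}$. For these $p$, \eqref{eq:rota} gives $\|\mathcal S_jf\|_p\le C_p\|f\|_p$. Interpolating with \eqref{eq:Sj} and summing over $j$, we obtain the proposition in the same open range. Finitely many iterations reach any $p>1$.
\end{proof}

\section{A multilinear estimate}

\begin{proposition}\label{prop:multi}
Let $q\ge2$ be an integer and $A\ge1$, and let $K$ be a sufficiently large integer in terms of $q$ and $A$. Suppose that $2^K\le N_0\le N_1$ and $N_2,\dots,N_q\ge2^KN_1$. Let $g_2,\dots,g_q$ be finitely supported, with $|g_l|\le1$ and $\|g_l\|_2\le\Lambda$. Then for every $j\le d$,
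\[
\Big\|\big(a_{N_1}^{[j]}-a_{N_0}^{[j]}\big)\prod_{l=2}^q\big(a_{N_l}^{[j]}g_l\big)\Big\|_2\le K^{-A}\Lambda.
\]
In particular, taking $q=2$, we have $|a_{N_1}^{[j]}-a_{N_0}^{[j]}|\,|a_{N_2}^{[j]}|\le K^{-A}$.
\end{proposition}

\begin{proof}
Put $F_l:=a_{N_l}^{[j]}g_l$, $F:=\prod_{l=2}^qF_l$ and $\lambda:=a_{N_1}-a_{N_0}$. All sums over $i$ run over $i\le j$. By telescoping, $|a_{N_1}^{[j]}-a_{N_0}^{[j]}|^2\le2\sum_i|\lambda(\xi_i)|$. So it suffices to show that
\begin{equation}\label{eq:goal}
\sum_i\int_{\T^{md}}|\lambda(\xi_i)||\widehat F(\xi)|^2\,d\xi\le CK^{-2A-1}\Lambda^2.
\end{equation}
Let $\varrho_l:=K^{e_l}$ for $2\le l\le q$, where the exponents are chosen successively so that
\[
\kappa e_l\ge A+1+(m+1)(e_2+\dots+e_{l-1}).
\]
Put $R:=2q\varrho_2\cdots\varrho_q$ and $\MM:=\MM_{2^KN_1}(R)$. We split the $i$-th integral according to whether $\xi_i\in\MM$.

\smallskip
\noindent\textbf{Major arcs.} Let $N':=2^{\lfloor K/2\rfloor}N_1$. We first show that
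\begin{equation}\label{eq:major}
|\lambda|\le CK^{-2A-1}\omega_{N'}\qquad\text{on }\MM.
\end{equation}
Take $r+\theta\in\MM$. Then $|\theta|_{N_1}\le R2^{-K}$ and $|\theta|_{N'}\le R2^{-K/2}\le1$. If $r\in H$, then $\omega_{N'}(r+\theta)=|\theta|_{N'}^2$, and \eqref{eq:taylor} gives $|\lambda(r+\theta)|\le C|\theta|_{N_1}^2\le C2^{-K}|\theta|_{N'}^2$. If $r\notin H$, then for each $h\in H$ some coordinate of $r-h$ has modulus at least $1/(R|H|)$, so $\omega_{N'}(r+\theta)=1$. In this case $|\lambda(r+\theta)|\le|\lambda(r)|+CR2^{-K}$. By Lemma~\ref{lem:circle}(ii), $\lambda(r)$ is smaller than any fixed power of $1/K$, since $R$ is a fixed power of $K$ up to a constant. This proves \eqref{eq:major}.

The function $1-a_{N'}^2$ is comparable with $\omega_{N'}$. It defines the Dirichlet form
\[
\mathcal E(F):=\sum_i\int(1-a_{N'}(\xi_i)^2)|\widehat F|^2\,d\xi
=\frac12\sum_i\sum_{y\in\Z^m}(\nu_{N'}*\nu_{N'})(y)\,\|F(\cdot+y^{(i)})-F\|_2^2,
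\]
where $y^{(i)}$ denotes $y$ placed in the $i$-th variable. As $|F_l|\le1$, the second expression shows that $\mathcal E(F)^{1/2}\le\sum_l\mathcal E(F_l)^{1/2}$. Moreover $\omega_{N'}\le\omega_{N_l}\le C(1-|a_{N_l}|)$, so the first expression and \eqref{eq:one} give $\mathcal E(F_l)\le C\Lambda^2$. By \eqref{eq:major}, the major arcs contribute $O(K^{-2A-1}\Lambda^2)$ to \eqref{eq:goal}.

\smallskip
\noindent\textbf{Minor arcs.} Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define on $\T^m$
\[
\Pi_l(\eta):=\sum_{\ord r\le\varrho_l}\ \prod_\alpha\chi\bigl(L_{N_l}^{|\alpha|}(\eta_\alpha-r_\alpha)/\varrho_l\bigr).
\]
There are at most $\varrho_l^{m+1}$ summands. They have disjoint supports, and their kernels have bounded $\ell^1$ norms. Let $\Pi_l^i$ be this multiplier acting in the $i$-th variable only. Then $\|\Pi_l^iF_l\|_\infty\le C\varrho_l^{m+1}$. For each $i$ write
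\[
F=\prod_{l=2}^q\Pi_l^iF_l+\sum_{l=2}^q\Big(\prod_{l'<l}\Pi_{l'}^iF_{l'}\Big)(F_l-\Pi_l^iF_l)\prod_{l'>l}F_{l'}.
\]
Spectra add under multiplication, so the Fourier transform of the first term vanishes unless $\xi_i\in\MM$. Hence
\[
\Big(\sum_i\int_{\xi_i\notin\MM}|\widehat F|^2\Big)^{1/2}\le C\sum_{l=2}^q(\varrho_2\cdots\varrho_{l-1})^{m+1}\Big(\sum_i\|F_l-\Pi_l^iF_l\|_2^2\Big)^{1/2}.
\]
Fix $\xi$, and let $t$ be the number of indices $i\le j$ with $\xi_i\notin\MM_{N_l}(\varrho_l)$. By Lemma~\ref{lem:circle}(i),
\[
\sum_i|1-\Pi_l(\xi_i)|^2\,|a_{N_l}^{[j]}(\xi)|^2\le t\,(C\varrho_l^{-\kappa})^{2t}\le C\varrho_l^{-2\kappa}.
\]
Thus $\sum_i\|F_l-\Pi_l^iF_l\|_2^2\le C\varrho_l^{-2\kappa}\Lambda^2$. By the choice of the $e_l$, the minor arcs contribute $O(K^{-2A-2}\Lambda^2)$ to \eqref{eq:goal}. This proves the first assertion. The second follows from it by homogeneity in $g_2$.
\end{proof}

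With this estimate we can run Bourgain's duality argument from \cite{B2}.

\begin{proposition}\label{prop:head}
For $p\in(1,2]$, $\eps\in(0,1)$ and $J\in\N$,
\[
\big\|\max_{N<2^J}|T_Nf|\big\|_p\le C_{p,\eps}J^\eps\|f\|_p.
\]
\end{proposition}

\begin{proof}
We may assume that $J$ is large. Put $K:=\lceil J^\eps\rceil$. By \eqref{eq:diff}, the blocks $I_k$ with $k<K$ contribute $O(K)$. Divide each remaining block into $2^l$ equal intervals, where $2^{l-1}<J^{1/(p-1)}\le2^l$. By \eqref{eq:diff}, replacing every $N$ by the left endpoint of its interval changes the maximal function by at most $C(J2^l)^{1/p}2^{-l}\|f\|_p\le C\|f\|_p$ in norm.

Sort the blocks by the residue of $k$ modulo $K+1$, and let $\mathcal N$ be the set of left endpoints in one class. Then $|\mathcal N|\le J^{C_p}$. Choose an integer $q\ge2$ whose conjugate exponent satisfies $q'<p$. By Marcinkiewicz interpolation, it suffices to show that $\max_{N\in\mathcal N}|T_Nf|$ is of weak type $(q',q')$ with a constant independent of $J$.

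Let $f\ge0$ be finitely supported. Partition $E:=\{\max_{N\in\mathcal N}T_Nf>1\}$ into sets $E_N$ on which $T_Nf>1$. Put
\[
V_k:=\sum_{N\in\mathcal N\cap I_k}T_N\mathbf 1_{E_N},\qquad V:=\sum_kV_k.
\]
Then $|E|\le\langle f,V\rangle\le\|f\|_{q'}\|V\|_q$, so we must prove $\|V\|_q^q\le C|E|$. We have pointwise
\[
V^q\le(2q)^q\sum_kV_k^q+2^qq!\sum_{k_1<\dots<k_q}V_{k_1}\cdots V_{k_q}.
\]
This is clear if $\max_kV_k>V/(2q)$. Otherwise the sum over ordered tuples of distinct indices is at least $(V/2)^q$. The dual of the maximal inequality for a single block gives $\sum_k\|V_k\|_q^q\le C|E|$.

After summation over $x$, the last sum over $k_1<\dots<k_q$ consists of at most $|\mathcal N|^q$ terms
\[
\Big\langle\mathbf 1_{E_{N_1}},\,T_{N_1}\prod_{l=2}^qT_{N_l}\mathbf 1_{E_{N_l}}\Big\rangle,\qquad N_l\in I_{k_l}.
\]
Here $N_l\ge2^KN_1$ for $l\ge2$. Since $d_{k_l}\ge j:=d_{k_1}$, we can write $T_{N_l}\mathbf 1_{E_{N_l}}=a_{N_l}^{[j]}g_l$ with $0\le g_l\le1$ and $\|g_l\|_2\le|E|^{1/2}$. Let $N_0:=2^K$. By Proposition~\ref{prop:multi}, replacing $T_{N_1}$ by $a_{N_0}^{[j]}$ changes each term by at most $K^{-A}|E|$. For large $A$ the total change is at most $|E|$. The modified terms are nonnegative, and by Proposition~\ref{prop:partial}(i) their sum is at most
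\[
\big\langle\mathbf 1_E,\ \sup_ka_{N_0}^{[d_k]}(V^{q-1})\big\rangle\le C|E|^{1/q}\|V\|_q^{q-1}.
\]
Thus $\|V\|_q^q\le C|E|+C|E|^{1/q}\|V\|_q^{q-1}$, which gives the claim.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
By interpolation with $\ell^\infty$ we may assume $p\in(1,2)$. Define
\[
\mathcal A_sf:=\max_{M_s\le N<M_{s+1}}|(T_N-T_N^s)f|,\qquad\mathcal B_sf:=\sup_{N\ge M_{s+1}}|(T_N^{s+1}-T_N^s)f|.
\]
Telescoping gives
\[
\sup_N|T_Nf|\le\max_{N<M_{s_0}}|T_Nf|+\sup_{N\ge M_{s_0}}|T_N^{s_0}f|+\sum_{s\ge s_0}(\mathcal A_sf+\mathcal B_sf).
\]
The first two terms are bounded on $\ell^p$. Fix $p_0\in(1,p)$. By Propositions~\ref{prop:model} and \ref{prop:head}, the norms of $\mathcal A_s$ and $\mathcal B_s$ on $\ell^{p_0}$ are $O_\eps(2^{\eps s})$ for every $\eps>0$. By interpolation, it therefore suffices to prove
\begin{equation}\label{eq:gain}
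\|\mathcal A_sf\|_2+\|\mathcal B_sf\|_2\le C2^{-cs}\|f\|_2.
\end{equation}

\smallskip
\noindent\textbf{The operator $\mathcal A_s$.} Let $J=2^{s+1}$ and $K=\lceil J^\eps\rceil$, with $\eps$ small. The relevant blocks are those with $J/2\le k<J$. Fix $\xi$, and let $k^*$ be the last such block containing some $N'$ with $|T_{N'}(\xi)|>J^{-4}$. If there is none, put $k^*=0$. In the blocks $k>k^*$ we have $|T_N(\xi)|\le J^{-4}$. If $k<k^*-K$, then $|a_{N'}^{[d_k]}(\xi)|\ge|T_{N'}(\xi)|>J^{-4}$. So Proposition~\ref{prop:multi}, with $A$ large, gives
\[
|T_N(\xi)-a_{M_s}^{[d_k]}(\xi)|\le J^{-4},\qquad N\in I_k.
\]
At most $K+1$ blocks remain.

Put $\lambda_N:=T_N-T_N^s$ and $\eta_k:=\max_{N\in I_k}|\lambda_N-\lambda_{2^k}|$. The preceding description of $T_N$, estimate \eqref{eq:zeta}, Proposition~\ref{prop:partial}(iii) and the monotonicity of $\HH_k$ in $k$ show that
\[
\sum_k\eta_k^{1/4}\le CK,\qquad\sum_k|\lambda_{2^{k+1}}-\lambda_{2^k}|\le CK.
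\]
Also $|\lambda_N|\le\delta_s$, by \eqref{eq:delta}. Apply Lemma~\ref{lem:RM}(i) to $\lambda_N-\lambda_{2^k}$ and Lemma~\ref{lem:RM}(ii) to $\lambda_{2^k}$. We obtain
\[
\|\mathcal A_sf\|_2\le C\bigl((\delta_s^{1/4}K)^{1/2}+s(\delta_sK)^{1/2}\bigr)\|f\|_2,
\]
which is acceptable if $\eps$ is small enough.

\smallskip
\noindent\textbf{The operator $\mathcal B_s$.} Now let $r_i,\theta_i,\rho_k,\zeta_k,\HH_k$ be the objects of Section~\ref{sec:model} at level $s+1$. For $\eta=r+\theta\in\T^m$, with $r$ a nearest point of $Q_{s+1}^{-1}\Z^m$, define
\[
\lambda(\eta):=\begin{cases}a_{M_{s-1}}(\eta)\,\mathbf 1_{\{r\in Q_s^{-1}\Z^m\}}&\text{if }r\notin H\text{ and }|\theta|_{M_{s+1}}\le1,\\ a_{M_s}(\eta)&\text{otherwise.}\end{cases}
\]
In the first case $\omega_{M_s}(\eta)=1$, and \eqref{eq:Psi} gives $\lambda(\eta)=a^s_{M_s}(\eta)+O(M_s^{-c})$. By Lemma~\ref{lem:model}, it follows that $|\lambda-a_{M_s}|\le C2^{-cs}(1-|a_{M_s}|)$ everywhere. We claim that
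\begin{equation}\label{eq:compare}
|T_N^s-\lambda^{[d_k]}\HH_k|\le C(\zeta_k+2^{-ck}),\qquad N\in I_k,\ N\ge M_{s+1}.
\end{equation}
For $\rho_k>1$ this follows from Lemma~\ref{lem:modelmult}, because $\rho_k$ is at least as large at level $s$ as at level $s+1$. Let $\rho_k\le1$. If $r_i\notin Q_s^{-1}\Z^m$ for some $i\le d_k$, then $\lambda^{[d_k]}=0$, while $|T_N^s|\le C(Q_{s+1}/N)^c\le C2^{-ck/2}$. Otherwise $\rho_k$ is the same at both levels, and $|T_N^s-a_{M_{s-1}}^{[d_k]}|\le C\rho_k$. Moreover $\lambda(\xi_i)$ differs from $a_{M_{s-1}}(\xi_i)$ only if $r_i\in H$, and then by $O(|\theta_i|^2_{2^k})$, by \eqref{eq:taylor}. So the two products differ by $O(\rho_k^2)$, and \eqref{eq:compare} follows.

Write
\[
T_N^{s+1}-T_N^s=\HH_k\big(a_{M_s}^{[d_k]}-\lambda^{[d_k]}\big)+\Delta_N.
\]
The maximal function of the first term has norm $O(2^{-cs})$ on $\ell^2$, by the positivity of $\HH_k$, \eqref{eq:rota} and Proposition~\ref{prop:partial}(ii). By \eqref{eq:delta} and Proposition~\ref{prop:diff}(i) we have $|\Delta_N|\le C2^{-cs}$. By \eqref{eq:zeta} and \eqref{eq:compare} we also have $|\Delta_N|\le C(\zeta_k+2^{-ck})$. Hence $\sum_k\max_{N\in I_k}|\Delta_N|^{1/2}\le C2^{-cs/4}$, and Lemma~\ref{lem:RM}(i) completes the proof of \eqref{eq:gain}.
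\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertion about primes is Theorem~\ref{thm:universal} with $d_k=d$. For polynomials, write $P_i(n)=\sum_\alpha n^\alpha v_{i,\alpha}$, and let $\Z^{md}$ act on $\Z^{d'}$ by the translations $v_{i,\alpha}$. Calder\'on's transference principle \cite{Cal} carries a maximal inequality for finitely supported kernels on $\Z^{md}$ to any measure-preserving action, with the same constant. This gives the version with signs. If $P_i$ is odd, then the signs do not change the average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
The maximal inequality follows from Theorem~\ref{thm:universal} by transference and monotone convergence. It therefore suffices to prove convergence for a set of functions spanning a dense subspace of $L^2(X)$.

Let $A_N^i$ be the average in the $i$-th variable alone. By Bourgain's theorem \cite{B2}, $A_N^if$ converges almost everywhere for $f\in L^2$, say to $A^if$. If $f_N\to f$ almost everywhere and $\sup_N|f_N|\in L^2$, then the maximal inequality gives $A_N^if_N\to A^if$ almost everywhere. By induction, for fixed $j$,
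\begin{equation}\label{eq:finite}
A_N^1\cdots A_N^jf\to\mathcal Q_jf:=A^1\cdots A^jf
\end{equation}
almost everywhere, with a majorant in $L^2$. This settles the case of bounded $(d_k)$, so let $d_k\to\infty$.

The operators $A^i$ are self-adjoint and commute. We have $a_N=1$ on $H$, and $\limsup_N|a_N|\le1-c_0$ outside $H$. By the spectral theorem, the spectrum of $A^i$ lies in $\{1\}\cup[-1+c_0,1-c_0]$, and every function fixed by $A^i$ is fixed by all $A_N^i$. If $f$ is fixed by all $A^i$ with $i>j$, then $A_Nf$ converges by \eqref{eq:finite}.

Suppose instead that $f$ is orthogonal to all such functions, for every $j$. On the joint spectrum of $f$, almost surely infinitely many of the $A^i$ have modulus at most $1-c_0$. Hence $\|\mathcal Q_jf\|_2\to0$. Apply the maximal inequality with $P_1,\dots,P_j$ replaced by $0$ to the function $\sup_{N\ge N'}|A_N^1\cdots A_N^jf|$, and let $N'\to\infty$. By \eqref{eq:finite} we get $\|\limsup_N|A_Nf|\|_2\le C\|\mathcal Q_jf\|_2$ for every $j$. So $A_Nf\to0$ almost everywhere.
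\end{proof}

It remains to justify the remark on symmetry made in the introduction.

\begin{proposition}\label{prop:odd}
Suppose that $P\in\Z[x]$ vanishes at $0$ and is not odd, and let $p\in(1,\infty)$. Then the $\ell^p$ norms of the maximal functions along $P(n_1)+\dots+P(n_d)$, and along $(P(n_1),\dots,P(n_d))$, tend to infinity with $d$.
\end{proposition}

\begin{proof}
By transference it is enough to consider the first orbit. The means $m_N=\E_{|n|\le N}P(n)$ are those of the even part of $P$, so $|m_N|\to\infty$. Fix $J$ radii with distinct means, and let $\sigma^2\ge1$ bound the corresponding variances. Put $w=2\sigma\sqrt d$ and $f=\mathbf 1_{[-2w,2w]}$. By Chebyshev's inequality, for each of these radii the average of $f$ is at least $3/4$ wherever $|x-dm_N|\le w$. For large $d$ these $J$ intervals are disjoint, so the norm is at least $cJ^{1/p}$.
\end{proof}

\end{document}
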